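\documentclass[10pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsfonts, amssymb, amsthm, amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Ex}[theorem]{Example}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\Hi}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}

\begin{document}
\title{On Plancherel multiplicities of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real reductive algebraic group and $H\subset G$ be an arbitrary algebraic subgroup. A unitary representation of $G$ has {\it finite multiplicities} if the multiplicity function of its direct integral decomposition is finite almost everywhere.

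We prove that $L^2(G/H)$ has finite multiplicities if and only if a minimal parabolic subgroup of $G$ has an open orbit on $G/H$. The same criterion holds for sections of finite rank unitary bundles, and for homogeneous spaces of any linear algebraic group containing $G$. As a consequence we characterize the reductive pairs all of whose unitary branching laws have finite multiplicities. The open orbit condition was known to be sufficient by a theorem of T.~Kobayashi and T.~Oshima, who proved its necessity for multiplicities of smooth, possibly non-unitary, representations.

{\bf Key words:} Plancherel decomposition, real spherical varieties, branching laws, wave operators.

{\bf AMS subject classification.} 14M27, 22E46, 43A85, 47A40.
\end{abstract}
\maketitle

\section{Introduction}
One of the first questions about the regular representation $L^2(G/H)$ of a real reductive group $G$ is whether irreducible representations enter it with finite multiplicities. For symmetric spaces they do~\cite{Ba}. More generally, they do whenever $G/H$ is {\it real spherical}, i.e. carries an open orbit of a minimal parabolic subgroup~\cite{KO, KS}, and Plancherel theory is now developed in this generality~\cite{DKKS, KuS}. For other homogeneous spaces there are general results on the support of the Plancherel measure, see~\cite{BK, HO}. The parallel question for restrictions belongs to the first stage of Kobayashi's program on branching laws~\cite[Section~1, A.1]{K}.

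Kobayashi and Oshima~\cite{KO} also proved a converse for smooth functions: if $H$ is algebraic and $G/H$ is not real spherical, then some irreducible Harish-Chandra module occurs in $C^\infty(G/H)$ infinitely often. This does not answer the question for $L^2(G/H)$, since that module need not be unitary and the Plancherel measure need not see it. For {\it bounded} multiplicities and reductive $H$ the gap was closed by Kitagawa~\cite{Ki}. His argument turns a uniform bound into a polynomial identity for invariant operators, and so it does not apply to multiplicities which are merely finite. To our knowledge it has remained open whether finiteness of the Plancherel multiplicities forces real sphericity.

In this article we show that it does, for every algebraic subgroup $H$. We allow unitary coefficients, and we allow spaces which are homogeneous only under a larger group. Hence we also obtain a necessary and sufficient condition for the finiteness of multiplicities in unitary branching laws. The same proof gives the criterion for bounded multiplicities with no assumption of reductivity on $H$.

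We compare a $G$-space $X$ with its horospherical degeneration $X_0$, whose spectrum is explicit. The two spaces share an open subset of full measure, so we get two representations of $G$ on one Hilbert space. A suitable central element of the enveloping algebra drives wave packets into a region where these representations are exponentially close, and the resulting wave operator embeds a part of $L^2(X_0)$ into $L^2(X)$.

The use of scattering theory in harmonic analysis is not new, see~\cite{STS} for Riemannian symmetric spaces. For spherical varieties the comparison with boundary degenerations is due to Bernstein and Sakellaridis--Venkatesh~\cite{SV} over $p$-adic fields and to Delorme--Knop--Kr\"otz--Schlichtkrull~\cite{DKKS} over $\R$. These works assume sphericity, which is exactly what we lack. We use instead Cook's time-dependent method~\cite{C}, which requires no information on the eigenfunctions on $X$.

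\section{Definitions}\label{Sdef}
Algebraic groups and varieties are defined over $\R$ and are denoted by bold letters. The group of real points of $\mathbf G$ is denoted by $G$, its identity component by $G^\circ$, and its Lie algebra by $\fg$. Throughout, $\mathbf G$ is connected and reductive, and $\mathbf P$ is a minimal parabolic $\R$-subgroup of $\mathbf G$.

\subsection{Multiplicities}\label{SSmult}
The group $G$ is of type I. Therefore a unitary representation $\Pi$ of $G$ on a separable Hilbert space has a decomposition
$$\Pi\cong\int^\oplus_{\widehat G}m_\Pi(\omega)\,\omega\;d\mu_\Pi(\omega),\qquad m_\Pi(\omega)\in\{1,2,\dots,\infty\},$$
where the class of $\mu_\Pi$ is unique and $m_\Pi$ is unique up to a null set. We say that $\Pi$ has {\it finite multiplicities} if $m_\Pi<\infty$ almost everywhere, and {\it bounded multiplicities} if $m_\Pi$ is essentially bounded.

A representation $\Pi'$ embeds into $\Pi$ if and only if $\mu_{\Pi'}$ is absolutely continuous with respect to $\mu_\Pi$ and $m_{\Pi'}\le m_\Pi$ holds $\mu_{\Pi'}$-almost everywhere, see~\cite[\S\S8, 18]{D}. In particular, if $\Pi$ contains a sum of $n\le\infty$ copies of a nonzero representation, then $m_\Pi\ge n$ on a set of positive measure.

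\subsection{Homogeneous spaces}
Let $\mathbf G'$ be a connected linear algebraic group containing $\mathbf G$, and let $\mathbf H$ be any algebraic subgroup of $\mathbf G'$. The basic case is $\mathbf G'=\mathbf G$. Put
$$\mathbf X:=\mathbf G'/\mathbf H,\qquad X:=G'/H.$$
Then $X$ is open in $\mathbf X(\R)$. Recall that a nonempty open set of real points of a smooth geometrically irreducible variety is Zariski dense, and that it meets a proper subvariety in a null set.

\begin{definition}
The space $X$ is {\it real spherical} if $P$ has an open orbit on $X$. It is {\it spherical} if a Borel subgroup of $\mathbf G_\C$ has an open orbit on $\mathbf X_\C$.
\end{definition}

For a Hermitian bundle $\V$ on a manifold $Z$ we denote by $L^2(Z,\V)$ and $C_c^\infty(Z,\V)$ the respective spaces of {\it half-densities} on $Z$ with values in $\V$. Thus no invariant measure is needed, and every isometric automorphism of $\V$ acts unitarily on $L^2(Z,\V)$.

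Fix a nonzero finite-dimensional unitary representation $\tau$ of $H$, and let $\V:=G'\times_H\tau$ be the associated bundle on $X$. We write $L^2(X,\tau)$ for $L^2(X,\V)$ considered as a representation of $G$. In other words, $L^2(X,\tau)$ is the restriction to $G$ of the unitarily induced representation $\Ind_H^{G'}\tau$.

\section{Main theorem}\label{Smain}
\begin{theorem}\label{Tmain}
Let $G$, $X$ and $\tau$ be as in Section~\ref{Sdef}. Then

(a) $L^2(X,\tau)$ has finite multiplicities if and only if $X$ is real spherical,

(b) $L^2(X,\tau)$ has bounded multiplicities if and only if $X$ is spherical.
\end{theorem}

Both ``if'' parts follow from~\cite{KO}. Part (b) was known for $G'=G$ and reductive $H$, and also for reductive $G'$ and parabolic $H$, see~\cite[Theorems~1.2, 1.3, 1.5]{Ki}. When $X$ is not real spherical, Corollary~\ref{Cinf} exhibits a series of representations which occurs with infinite multiplicity.

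We state two consequences. They are proved at the end of Section~\ref{Sproof}.

\begin{corollary}\label{Cind}
For an algebraic subgroup $\mathbf H\subset\mathbf G$ the following conditions are equivalent:

(1) $\Ind_H^G\tau$ has finite multiplicities for some nonzero finite-dimensional unitary $\tau$,

(2) $\Ind_H^G\tau$ has finite multiplicities for all such $\tau$,

(3) every irreducible Harish-Chandra module has finite multiplicity in $C^\infty(G/H)$.
\end{corollary}

\begin{corollary}\label{Cres}
Assume that $\mathbf G'$ is reductive, and let $P'$ be a minimal parabolic subgroup of $G'$. The following conditions are equivalent:

(1) the restriction to $G$ of every irreducible unitary representation of $G'$ has finite multiplicities,

(2) the restriction to $G$ of at least one unitary principal series representation $\Ind_{P'}^{G'}\tau$ has finite multiplicities,

(3) $P$ has an open orbit on $G'/P'$.
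\end{corollary}

\begin{Ex}
Some algebraic assumptions are needed in Theorem~\ref{Tmain}. If $\Gamma$ is a cocompact lattice in $G={\rm SL}(2,\R)$, then $L^2(G/\Gamma)$ has finite multiplicities and $P$ has no open orbit on $G/\Gamma$. Nor can $\V$ be an arbitrary equivariant Hermitian bundle. Indeed, let $g\in\R^\times$ act trivially on $X=\R$, and by $|g|^{ix}$ on the fiber over $x$ of the trivial line bundle. The resulting representation is multiplicity free.
\end{Ex}

\section{Horospherical degeneration}\label{Shor}
For a connected reductive group $\mathbf L$ we denote by $\mathbf L_n$ the product of the noncompact almost $\R$-simple factors of $[\mathbf L,\mathbf L]$. By Chevalley's theorem $\mathbf X$ is a locally closed subvariety of $\mathbb P(V)$ for some real $\mathbf G'$-module $V$. The following lemma is a form of the local structure theorem~\cite{BLV, Kn, KK}. We include the standard proof.

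\begin{lemma}\label{Llst}
There exist a parabolic subgroup $\mathbf Q\supset\mathbf P$ with a Levi decomposition $\mathbf Q=\mathbf L\mathbf U$ and a smooth, geometrically irreducible, locally closed $\mathbf L$-stable subvariety $\mathbf S\subset\mathbf X$ such that

(1) the action map $\mathbf U\times\mathbf S\to\mathbf X$ is an open embedding,

(2) $\mathbf L_n$ acts trivially on $\mathbf S$.
\end{lemma}
\begin{proof}
We prove this by induction on $\dim\mathbf G$, for all smooth, geometrically irreducible, locally closed $\mathbf G$-stable subvarieties $\mathbf X\subset\mathbb P(V)$ having a real point. We may assume that $\mathbf X$ spans $V$. If $\mathbf G_n$ acts trivially on $\mathbf X$, take $\mathbf Q=\mathbf G$ and $\mathbf S=\mathbf X$.

Otherwise let $\mathbf N$ be the unipotent radical of $\mathbf P$, let $\mathbf T\subset\mathbf P$ be a maximal split torus, and let $\mathbf Z$ be its centralizer. Then $Z$ is the product of $T^\circ$ and a compact group. There is a $\mathbf T$-weight space in $(V^*)^N$ whose weight is nonzero on $\mathfrak t\cap\fg_n$. Choose a basis $\{l_i\}$ of this space which is orthonormal for a scalar product invariant under the compact factor of $Z$, and put $f:=\sum l_i^2$. Then $f$ is a $\mathbf P$-eigenvector, and $f|_{\mathbf X}\ne0$ because $\mathbf X(\R)$ is Zariski dense. The stabilizer of the line $\R f$ is a proper parabolic subgroup $\mathbf Q_1=\mathbf L_1\mathbf U_1$, where we take $\mathbf L_1\supset\mathbf Z$.

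Let $\chi\in\fg^*$ be the character of $\mathfrak q_1$ on $\R f$, extended by zero on the opposite nilradical. Since $f$ is a highest weight vector, $\langle\chi,\alpha^\vee\rangle\neq0$ for all roots $\alpha$ of $(\mathfrak u_1)_\C$. Hence $\mathbf U_1$ acts simply transitively on $\chi+\mathfrak q_1^\bot$. The map
$$\kappa:\mathbf X_f\to\chi+\mathfrak q_1^\bot,\qquad \kappa([v])(\xi):=\frac{(\xi f)(v)}{f(v)},$$
defined on the open set $\mathbf X_f$ where $f\ne0$, is $\mathbf Q_1$-equivariant. Therefore $\mathbf X_f\cong\mathbf U_1\times\kappa^{-1}(\chi)$. It remains to apply the induction hypothesis to the action of $\mathbf L_1$ on $\kappa^{-1}(\chi)$ and to the minimal parabolic subgroup $\mathbf P\cap\mathbf L_1$.
\end{proof}

Put $S:=\mathbf S(\R)\cap X$. Then $X^\circ:=US\cong U\times S$ is an open subset of $X$ of full measure.

Let $L={}^0\!L\times A$ be the Langlands decomposition, so that $A=\exp\fa$ is the identity component of the maximal split central torus of $L$. The group
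$$M:={}^0\!L/L_n^\circ$$
is compact. The group $L_n^\circ$ fixes each point of $S$ and has no nontrivial finite-dimensional unitary representations. Hence $L$ acts on $S$ and on $\V|_S$ through $M\times A$.

\begin{lemma}\label{Lslice}
After replacing $\mathbf S$ by a dense open $\mathbf L$-stable subset, there exist a decomposition $\fa=\fa_0\oplus\fa_1$ and a closed $M$-stable submanifold $Y\subset S$ such that, for $A_i:=\exp\fa_i$,

(1) $A_0$ acts trivially on $S$, and the action map $A_1\times Y\to S$ is a diffeomorphism,

(2) the characters by which $A_0$ acts on the fiber $\V_s$ are locally constant in $s\in S$.
\end{lemma}
\begin{proof}
Let $V'\subset V$ be the span of the lines belonging to $S$. The perfect group $L_n^\circ$ acts trivially on each of these lines. Thus $V'$ is an $(M\times A)$-module, and we fix an $M$-invariant Euclidean norm on it. Let $V'=\bigoplus V'_\nu$ be its decomposition into weight spaces of $\fa$. None of the components $v_\nu$ vanishes for all $[v]\in\mathbf S$, and we remove their zero loci from $\mathbf S$.

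Let $\fa_0\subset\fa$ be the subspace on which all the weights $\nu$ coincide, and let $\fa_1$ be a complement. Then $A_0$ acts trivially on $S$. Choose weights $\nu_0,\dots,\nu_r$ such that the differences $\nu_j-\nu_0$ restrict to a basis of $\fa_1^*$. Define $\phi:S\to\fa_1$ by
$$(\nu_j-\nu_0)\bigl(\phi([v])\bigr)=\log\bigl(|v_{\nu_j}|/|v_{\nu_0}|\bigr),\qquad 1\le j\le r.$$
This map is smooth and $M$-invariant, and $\phi(\exp(x)s)=\phi(s)+x$ for $x\in\fa_1$. Hence (1) holds for $Y:=\phi^{-1}(0)$.

The space $\fa_0$ is the Lie algebra of a split torus $\mathbf A_0$. If $s=gH\in S$ then $g^{-1}\mathbf A_0g\subset\mathbf H$. All maximal split tori of $\mathbf H$ are conjugate under $H$~\cite[\S15]{Bo}. So, changing $g$ within its coset, we may assume that $g^{-1}\mathbf A_0g$ lies in a fixed torus of $\mathbf H$. There are only countably many homomorphisms between two algebraic tori. It follows that, for $x\in\fa_0$, the characteristic polynomial of $x$ on $\V_s$ takes countably many values. It is continuous in $s$, hence locally constant. This gives (2).
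\end{proof}

By Lemma~\ref{Lslice}(2) and the Peter--Weyl theorem we have a discrete decomposition
$$L^2(Y,\V)\cong\bigoplus_\sigma n_\sigma\,\sigma,\qquad 0\le n_\sigma\le\infty,$$
where $\sigma$ runs over the irreducible unitary representations of $M\times A_0$. Moreover, the isotypic projections preserve $C_c^\infty(Y,\V)$. Denote by $E_\sigma$ the $\sigma$-isotypic part of $C_c^\infty(Y,\V)$. It is dense in the $\sigma$-isotypic part of $L^2(Y,\V)$.

Let $\bar Q=L\bar U$ be the parabolic subgroup opposite to $Q$. We let $\bar U$ act trivially on $S$ and on $\V|_S$.

\begin{definition}
The {\it horospherical degeneration} of $(X,\V)$ is the manifold $X_0:=G\times_{\bar Q}S$ together with the bundle $\V_0:=G\times_{\bar Q}\V|_S$.
\end{definition}

For $\lambda\in\fa_1^*$ put $\pi_{\sigma,\lambda}:=\Ind_{\bar Q}^G(\sigma\otimes e^{i\lambda})$. The Fourier transform on $\fa_1$ gives
\begin{equation}\label{Ehor}
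L^2(X_0,\V_0)\cong\Ind_{\bar Q}^GL^2(S,\V)\cong\bigoplus_\sigma n_\sigma\int_{\fa_1^*}^\oplus\pi_{\sigma,\lambda}\,d\lambda.
\end{equation}
We allow $\fa_1=0$, in which case $d\lambda$ is a point mass.

The subset $U\times S$ of $X_0$ is open and of full measure. We identify it with $X^\circ$, and we identify the bundles $\V_0$ and $\V$ over it in the same way. These identifications are $Q$-equivariant. Thus the Hilbert space
$$\Hi:=L^2(X^\circ,\V)=L^2(\fa_1)\mathbin{\hat\otimes}L^2(U)\mathbin{\hat\otimes}L^2(Y,\V)$$
carries two unitary representations of $G$: the representation $\pi$ coming from $X$, and the representation $\pi_0$ coming from $X_0$. Elements of $C_c^\infty(X^\circ,\V)$ are smooth vectors for both.

For $x\in\fa$ define
$$R_x(us):=u\exp(x)s,\qquad u\in U,\ s\in S.$$
We use the same symbol for the induced unitary operator on $\Hi$. It commutes with $\pi_0(G)$, because $A$ is central in $L$. For $x\in\fa_1$ it is a translation in the first tensor factor, and for $x\in\fa_0$ it is the action of $\exp x$ on the last one.

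Let $\Sigma$ be the set of weights of $\fa$ in $\mathfrak u$. Put
$$\fa^-:=\{x\in\fa\mid\alpha(x)<0\text{ for all }\alpha\in\Sigma\},\qquad \varepsilon(x):=\max_{\alpha\in\Sigma}e^{\alpha(x)}.$$
The cone $\fa^-$ is open and nonempty. If $\Sigma$ is empty then $\pi=\pi_0$, and we put $\varepsilon:=0$. A set of smooth sections is {\it bounded in $C_c^\infty$} if the sections are supported in a common compact set and their derivatives of each order are uniformly bounded.

\begin{lemma}\label{Lasym}
Let $\mathcal B$ be a bounded subset of $C_c^\infty(X^\circ,\V)$. The following estimates hold for sufficiently small $\varepsilon(x)$, uniformly in $h\in\mathcal B$.

(a) If $z\in{\rm U}(\fg_\C)$, then $\|(\pi(z)-\pi_0(z))R_xh\|=O(\varepsilon(x))$.

(b) Let $g\in G$, and put $U_g:=\{u\in U\mid gu\in Q\bar U\}$. If $\mathcal B$ is bounded in $C_c^\infty(U_gS,\V)$, then
$$\|(\pi(g)-\pi_0(g))R_xh\|=O(\varepsilon(x)).$$
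\end{lemma}
\begin{proof}
Let $\tilde S\subset G'$ be the preimage of $S$. Then $U\times\tilde S\to G'$ is an open embedding, and $U\tilde S\to X^\circ$ is the principal $H$-bundle with which $\V$ is associated. The formula for $R_x$ makes sense on $U\tilde S$, and there $R_x$ commutes with $Q$.

For $c=(c_\alpha)\in\R^\Sigma$ define smooth self-maps of $U$ and of $\bar U$ by
$$c\cdot\exp\Bigl(\sum_{\alpha\in\Sigma}\xi_{\pm\alpha}\Bigr):=\exp\Bigl(\sum_{\alpha\in\Sigma}c_\alpha\xi_{\pm\alpha}\Bigr),$$
where $\xi_{\pm\alpha}$ has weight $\pm\alpha$. If $a=\exp x$ and $c_\alpha=e^{\alpha(x)}$, then $c\cdot u=aua^{-1}$ and $c\cdot\bar u=a^{-1}\bar ua$.

Let $g\in G$, $u\in U_g$ and $s\in\tilde S$. Write $gu=q\bar u$ with $q\in Q$ and $\bar u\in\bar U$. For $c$ close to $0$ the element $c\cdot\bar u$ is close to $1$. Hence $(c\cdot\bar u)s=u's'$ for unique $u'\in U$ and $s'\in\tilde S$. Put
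$$\Phi(c,g,us):=q\,(c\cdot u')\,s'.$$
The map $\Phi$ is defined and smooth on an open set containing all triples $(0,g,us)$ with $u\in U_g$. It commutes with the right action of $H$, so it gives a smooth family of maps of the bundle $\V$. For $c=0$ we get $us\mapsto qs$, which is the action of $g$ on $\V_0$. For $c_\alpha=e^{\alpha(x)}$ we have
$$gR_x(us)=q\bar uas=qa(c\cdot\bar u)s=qau's'=q(c\cdot u')as'=R_x\Phi(c,g,us).$$
Thus $R_x^{-1}gR_x=\Phi(c,g,\cdot)$ for this value of $c$, and $\max|c_\alpha|=\varepsilon(x)$.

We have $\Phi(c,1,\cdot)={\rm id}$. Differentiate in $g$ at $g=1$. We see that, for $\xi\in\fg$ and over any relatively compact open subset of $X^\circ$, the operator $R_x^{-1}\pi(\xi)R_x$ belongs to a family of first order differential operators whose coefficients are smooth in $c$ near $0$. The value of this family at $c=0$ is $\pi_0(\xi)$. Taking products, we get
$$\|R_x^{-1}\pi(z)R_xh-\pi_0(z)h\|=O(\varepsilon(x)).$$
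This is (a), since $R_x$ is unitary and commutes with $\pi_0$.

For (b), let $C\subset U_gS$ be a compact set supporting all $h\in\mathcal B$. Let $C'\subset U_{g^{-1}}S$ be a compact neighbourhood of the image of $C$ under $\Phi(0,g,\cdot)$. For small $c$ the map $\Phi(c,g,\cdot)$ sends $C$ into $C'$. So $R_x^{-1}\pi(g)R_xh$ is supported in $C'$, and on $C'$ it is the pullback of $h$ by $\Phi(c,g^{-1},\cdot)$. This pullback is smooth in $c$, with bounds uniform in $h$, and equals $\pi_0(g)h$ at $c=0$. This gives (b).
\end{proof}

\section{Proof of Theorem~\ref{Tmain}}\label{Sproof}
We keep the notation of Section~\ref{Shor}. We deduce Theorem~\ref{Tmain} from four propositions.

\begin{proposition}\label{Psuff}
If $X$ is real spherical (respectively spherical), then $L^2(X,\tau)$ has finite (respectively bounded) multiplicities.
\end{proposition}

\begin{proposition}\label{Pwave}
Let $n_\sigma\ne0$. Then every $\lambda_0\in\fa_1^*$ outside a proper algebraic subset has an open neighbourhood $O$ such that $n_\sigma\int_O^\oplus\pi_{\sigma,\lambda}\,d\lambda$ is isomorphic to a subrepresentation of $L^2(X,\tau)$.
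\end{proposition}

\begin{proposition}\label{Pinf}
If $X$ is not real spherical, then every nonzero $n_\sigma$ is infinite.
\end{proposition}

\begin{proposition}\label{Punb}
If $X$ is not spherical, then $\sup_\sigma n_\sigma=\infty$.
\end{proposition}

Indeed, $L^2(Y,\V)\neq0$, so some $n_\sigma$ is nonzero. For each such $\sigma$, Proposition~\ref{Pwave} and Subsection~\ref{SSmult} show that the multiplicity function of $L^2(X,\tau)$ is at least $n_\sigma$ on a set of positive measure. Hence Propositions~\ref{Pinf} and~\ref{Punb} give the ``only if'' parts of the theorem. Proposition~\ref{Psuff} gives the ``if'' parts.

\begin{proof}[Proof of Proposition~\ref{Psuff}]
This is a combination of known results. In both cases $\mathbf G$ has an open orbit on $\mathbf X$. So, up to a null set, $X$ is a finite union of open $G$-orbits. Each of them is Zariski dense, and hence real spherical (respectively spherical). It is enough to consider $\Pi:=L^2(Z,\V)$ for one such orbit $Z$.

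The space $\mathcal E:=C_c^\infty(Z,\V)$ is a smooth nuclear $G$-module which is continuously and densely embedded into $\Pi$. In this situation the Gelfand--Kostyuchenko theorem, see~\cite[\S\S1, 2]{Be}, gives
\begin{equation}\label{EGK}
m_\Pi(\omega)\le\dim\Hom_G(\mathcal E,\omega^\infty)\quad\text{for $\mu_\Pi$-almost all }\omega.
\end{equation}
Passing to adjoints, we bound the right-hand side by the dimension of the space of homomorphisms from the Harish-Chandra module of $\omega$ to the space of distributional $\V$-valued half-densities on $Z$. By~\cite[Theorems A(1), B(1)]{KO}, for any homogeneous bundle of finite rank this dimension is finite if $Z$ is real spherical, and is bounded independently of $\omega$ if $Z$ is spherical. (These theorems hold for linear reductive groups, see~\cite[Section~1]{KO}.)
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pwave}]
Put $r:=\dim\fa_1$. Fix $w=w_0+w_1\in\fa^-$, where $w_i\in\fa_i$. Let ${\rm Z}(\fg)$ be the center of ${\rm U}(\fg_\C)$. We equip ${\rm U}(\fg_\C)$ with the antilinear anti-involution such that $\xi^*=-\xi$ for $\xi\in\fg$.

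An element $z\in{\rm Z}(\fg)$ acts on $\pi_{\sigma,\lambda}$ by a scalar $p_z(\lambda)$. This scalar is the value of the Harish-Chandra image of $z$ at $\Lambda_\sigma+i\lambda$, where $\Lambda_\sigma$ is the infinitesimal character of the $L$-module $\sigma$. Thus $p_z$ is a polynomial on $\fa_1^*$. If $z=z^*$ then $p_z$ is real, because $\pi_{\sigma,\lambda}$ is unitary. The element $z$ which we use is provided by the following lemma.

\begin{lemma}\label{Lz}
For $\lambda_0\in\fa_1^*$ outside a proper algebraic subset there exists $z=z^*\in{\rm Z}(\fg)$ with $dp_z(\lambda_0)=w_1$.
\end{lemma}
\begin{proof}
Polynomials on the dual of a Cartan subalgebra are integral over the Weyl group invariants. Restricting them to an affine subspace, we see that $\C[\fa_1^*]$ is integral over $\{p_z\mid z\in{\rm Z}(\fg)\}$. Self-adjoint elements span ${\rm Z}(\fg)$. Hence there are self-adjoint $z_1,\dots,z_r$ such that $p_{z_1},\dots,p_{z_r}$ are algebraically independent. Their Jacobian is a nonzero polynomial. If it does not vanish at $\lambda_0$, we take for $z$ a suitable real linear combination of $z_1,\dots,z_r$. (For $r=0$ we take $z=0$.)
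\end{proof}

Fix such $\lambda_0$ and $z$, and put $p:=p_z$. Choose $\beta\in C_c^\infty(\fa_1)$ such that $\beta=1$ near $w_1$ and $w_0+\supp\beta\subset\fa^-$. Choose a bounded open set $O\ni\lambda_0$ such that $\beta=1$ on a neighbourhood of $dp(\overline O)$. Let $\Hi_O\subset\Hi$ be the closed span of the vectors
\begin{equation}\label{Ef}
f=\psi\otimes e,\qquad\psi(x)=\int e^{-i\lambda(x)}\varphi(\lambda)\,d\lambda,\quad\varphi\in C_c^\infty(O),\quad e\in C_c^\infty(U)\otimes E_\sigma.
\end{equation}
Under~(\ref{Ehor}) the space $\Hi_O$ is the subrepresentation $n_\sigma\int_O^\oplus\pi_{\sigma,\lambda}\,d\lambda$ of $\pi_0$. We have to embed it into $\pi$.

A symmetric central element of the enveloping algebra is essentially self-adjoint on the smooth vectors of any unitary representation~\cite{Se, NS}. Let $T$ and $T_0$ be the closures of $\pi(z)$ and $\pi_0(z)$. Since $\mathbf G$ is connected, $z$ is ${\rm Ad}(G)$-invariant. Hence $e^{itT}$ commutes with $\pi(G)$, and $e^{itT_0}$ commutes with $\pi_0(G)$. On the summand of~(\ref{Ehor}) indexed by $\sigma$, the operator $T_0$ is the constant coefficient operator $p(i\partial)$ in the variable $x\in\fa_1$. We will show that
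\begin{equation}\label{Ewave}
\Omega f:=\lim_{t\to+\infty}e^{-itT}e^{itT_0}f
\end{equation}
exists for all $f\in\Hi_O$ and intertwines $\pi_0$ with $\pi$.

{\it Step 1: localization of a wave packet.} Let $f$ be as in~(\ref{Ef}) and $t\ge1$. Then
$$f_t:=e^{itT_0}f=\psi_t\otimes e,\qquad\psi_t(x)=\int e^{i(tp(\lambda)-\lambda(x))}\varphi(\lambda)\,d\lambda.$$
Put
$$\theta_t(x):=\beta(x/t)\psi_t(x),\qquad\tilde f_t:=\theta_t\otimes e\in C_c^\infty(X^\circ,\V).$$
By the choice of $O$ there is $\delta>0$ such that
$$|t\,dp(\lambda)-x|\ge\delta(t+|x|)\quad\text{whenever }\lambda\in O\text{ and }x/t\in\supp(1-\beta).$$
The higher $\lambda$-derivatives of the phase are $O(t)$. So repeated integration by parts in $\lambda$ shows that $\psi_t-\theta_t$ and each of its derivatives in $(t,x)$ are $O((t+|x|)^{-N})$ for every $N$. Since $\partial_t\psi_t=ip(i\partial)\psi_t$, we get
\begin{equation}\label{Efree}
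\|f_t-\tilde f_t\|=O(t^{-2}),\qquad\|\partial_t\tilde f_t-i\pi_0(z)\tilde f_t\|=O(t^{-2}).
\end{equation}

{\it Step 2: comparison of $\pi$ and $\pi_0$ on $\tilde f_t$.} Each $x$-derivative of $\theta_t$ is bounded uniformly in $x$ and in $t\ge1$. Take a partition of unity on $\fa_1$ consisting of the translates of one test function by a lattice. It splits $\theta_t$ into $O(t^r)$ terms $\eta_j(\,\cdot-y_j)$. Here the functions $\eta_j$ lie in a bounded subset of $C_c^\infty(\fa_1)$ which does not depend on $t$, and the points $y_j$ lie within a fixed distance of $t\supp\beta$.

The operator $R_{tw_0}$ acts on $\eta_j\otimes e$ by a scalar of absolute value $1$, because $A_0$ acts on $E_\sigma$ by a unitary character. After absorbing this scalar into $\eta_j$ we have
$$\tilde f_t=\sum_jR_{x_j}(\eta_j\otimes e),\qquad x_j:=tw_0+y_j.$$
The set $w_0+\supp\beta$ is a compact subset of $\fa^-$. Hence $\varepsilon(x_j)=O(e^{-\gamma t})$ for some $\gamma>0$, uniformly in $j$. Lemma~\ref{Lasym} now gives
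\begin{equation}\label{Ez}
\|(\pi(z)-\pi_0(z))\tilde f_t\|=O(t^re^{-\gamma t}),
\end{equation}
and, for $g\in G$,
\begin{equation}\label{Eg}
\|(\pi(g)-\pi_0(g))\tilde f_t\|=O(t^re^{-\gamma t})\quad\text{if }e\in C_c^\infty(U_g)\otimes E_\sigma.
\end{equation}

{\it Step 3: existence of $\Omega$.} The curve $t\mapsto\tilde f_t$ is smooth in $C_c^\infty(X^\circ,\V)$, so
$$\frac d{dt}\,e^{-itT}\tilde f_t=e^{-itT}\bigl(\partial_t\tilde f_t-i\pi(z)\tilde f_t\bigr).$$
By~(\ref{Efree}) and~(\ref{Ez}) the norm of the right-hand side is integrable on $[1,\infty)$. Thus $e^{-itT}\tilde f_t$ converges, and by~(\ref{Efree}) so does $e^{-itT}f_t$. The operators in~(\ref{Ewave}) are unitary. Therefore the limit exists on the whole of $\Hi_O$, and $\Omega:\Hi_O\to\Hi$ is an isometry.

{\it Step 4: equivariance of $\Omega$.} Fix $g\in G$. The complement of $U_g$ in $U$ is a proper algebraic subset. So the vectors~(\ref{Ef}) with $e\in C_c^\infty(U_g)\otimes E_\sigma$ span a dense subspace of $\Hi_O$. For such a vector $f$ we have
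$$\pi(g)\Omega f-\Omega\pi_0(g)f=\lim_{t\to+\infty}e^{-itT}(\pi(g)-\pi_0(g))f_t=0$$
by~(\ref{Efree}) and~(\ref{Eg}). Hence $\pi(g)\Omega=\Omega\pi_0(g)$ on $\Hi_O$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pinf}]
Suppose that an orbit $My$ is open in $Y$. Then $Qy=UA_1My$ is open in $X$, and so $\mathfrak q\cdot y=T_yX$. But $\mathfrak q=\mathfrak p+\mathfrak l_n$ and $\mathfrak l_n\cdot y=0$. Thus $Py$ is open, contrary to the assumption. Therefore all $M$-orbits in $Y$ are compact and nowhere dense.

Let $0\ne e\in E_\sigma$. The open set on which $e$ does not vanish meets infinitely many $M$-orbits. Take any $k$ of them. As $M$ is compact, there are smooth $M$-invariant functions $b_1,\dots,b_k$ on $Y$ with disjoint supports such that $b_j=1$ on the $j$th orbit. The sections $b_1e,\dots,b_ke$ lie in $E_\sigma$ and are linearly independent. So $\dim E_\sigma=\infty$. Since $\dim\sigma<\infty$, we get $n_\sigma=\infty$.
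\end{proof}

\begin{proof}[Proof of Proposition~\ref{Punb}]
We adapt the classical argument of Vinberg and Kimelfeld~\cite{VK}. Let $B_L$ be a Borel subgroup of $\mathbf L_\C$. Then $B_L\mathbf U_\C$ is a Borel subgroup of $\mathbf G_\C$, so by Lemma~\ref{Llst} the group $B_L$ has no open orbit on $\mathbf S_\C$. By Rosenlicht's theorem there is a nonconstant $B_L$-invariant rational function on $\mathbf S_\C$. It can be written as $f_1/f_2$, where $f_1,f_2$ are $B_L$-eigenvectors of the same weight and the same degree $d$ in the homogeneous coordinate ring of the closure of $\mathbf S_\C$ in $\mathbb P(V'_\C)$, see~\cite[\S\S2.3, 3.2]{PV}. Multiplying both by $f_2$, we may assume that $d$ is even.

Using the norm from the proof of Lemma~\ref{Lslice}, put
$$F_j([v]):=f_j(v)/|v|^d,\qquad [v]\in Y,\quad j=1,2.$$
These are smooth $M$-finite functions on $Y$. They are eigenvectors of the same weight for the Borel subalgebra $\mathfrak b_M\subset\mathfrak m_\C$ determined by $B_L$.

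No nonzero homogeneous polynomial in $F_1,F_2$ vanishes on a nonempty open subset of $Y$. Indeed, the same polynomial in $f_1,f_2$ is an $A$-eigenvector. It would vanish on an open subset of $S=A_1Y$, hence on $\mathbf S$, and then $f_1/f_2$ would be constant.

Choose $\sigma$ with $n_\sigma\neq0$ and a nonzero $\mathfrak b_M$-eigenvector $e\in E_\sigma$. For each $k$ the sections
$$F_1^jF_2^{k-j}e,\qquad 0\le j\le k,$$
are linearly independent and $M$-finite. They are $\mathfrak b_M$-eigenvectors of the same weight, and $A_0$ acts on them by the same character. So some irreducible representation $\sigma'$ of $M^\circ\times A_0$ occurs in $L^2(Y,\V)$ at least $k+1$ times. The representation of $M\times A_0$ induced from $\sigma'$ has length at most $[M:M^\circ]$. By Frobenius reciprocity one of its irreducible summands occurs in $L^2(Y,\V)$ at least $(k+1)/[M:M^\circ]$ times. As $k$ is arbitrary, the proposition follows.
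\end{proof}

Theorem~\ref{Tmain} is proved. The proof also shows where the infinite multiplicities occur.

\begin{corollary}\label{Cinf}
If $X$ is not real spherical, then $L^2(X,\tau)$ contains a direct sum of infinitely many copies of $L^2(X_0,\V_0)$.
\end{corollary}
\begin{proof}
There are countably many $\sigma$ with $n_\sigma\ne0$. For each of them, countably many of the sets $O$ from Proposition~\ref{Pwave} cover $\fa_1^*$ up to a null set. By~(\ref{Ehor}) and Propositions~\ref{Pwave} and~\ref{Pinf}, the measure $\mu_{\pi_0}$ is absolutely continuous with respect to $\mu_\pi$, and $m_\pi=\infty$ holds $\mu_{\pi_0}$-almost everywhere. It remains to apply the criterion of Subsection~\ref{SSmult}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cind}]
Each of the three conditions is equivalent to the real sphericity of $G/H$. For (1) and (2) this is Theorem~\ref{Tmain}(a), and for (3) it is~\cite[Theorem~A]{KO}.
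\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cres}]
A unitary principal series representation is a finite sum of irreducible ones, so (1) implies (2). Theorem~\ref{Tmain}(a) for $X=G'/P'$ shows that (2) implies (3).

Assume (3), and let $\Pi$ be an irreducible unitary representation of $G'$. By~\cite[Theorem~C(1)]{KO} we have $\dim\Hom_G(\Pi^\infty,\omega^\infty)<\infty$ for all $\omega\in\widehat G$. The space $\Pi^\infty$ of $G'$-smooth vectors is nuclear, so~(\ref{EGK}) applies to $\Pi|_G$ with $\mathcal E=\Pi^\infty$. This gives (1).
\end{proof}

\begin{thebibliography}{DKKS}
\bibitem[Ba]{Ba} E. P. van den Ban, {\it Invariant differential operators on a semisimple symmetric space and finite multiplicities in a Plancherel formula}, Ark. Mat. {\bf 25} (1987), 175--187.
\bibitem[BK]{BK} Y. Benoist, T. Kobayashi, {\it Tempered homogeneous spaces II}, arXiv:1706.10131.
\bibitem[Be]{Be} J. Bernstein, {\it On the support of Plancherel measure}, J. Geom. Phys. {\bf 5} (1988), 663--710.
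\bibitem[Bo]{Bo} A. Borel, {\it Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem[BLV]{BLV} M. Brion, D. Luna, Th. Vust, {\it Espaces homog\`enes sph\'eriques}, Invent. Math. {\bf 84} (1986), 617--632.
\bibitem[C]{C} J. M. Cook, {\it Convergence to the M{\o}ller wave-matrix}, J. Math. and Phys. {\bf 36} (1957), 82--87.
\bibitem[DKKS]{DKKS} P. Delorme, F. Knop, B. Kr\"otz, H. Schlichtkrull, {\it Plancherel theory for real spherical spaces: construction of the Bernstein morphisms}, J. Amer. Math. Soc. {\bf 34} (2021), 815--908.
\bibitem[D]{D} J. Dixmier, {\it $C^*$-algebras}, North-Holland, 1977.
\bibitem[HO]{HO} B. Harris, Y. Oshima, {\it On the asymptotic support of Plancherel measures for homogeneous spaces}, Duke Math. J. {\bf 173} (2024).
\bibitem[Ki]{Ki} M. Kitagawa, {\it Uniformly bounded multiplicities, polynomial identities and coisotropic actions}, arXiv:2109.05555.
\bibitem[Kn]{Kn} F. Knop, {\it The asymptotic behavior of invariant collective motion}, Invent. Math. {\bf 116} (1994), 309--328.
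\bibitem[KK]{KK} F. Knop, B. Kr\"otz, {\it Reductive group actions}, arXiv:1604.01005.
\bibitem[K]{K} T. Kobayashi, {\it A program for branching problems in the representation theory of real reductive groups}, in: Representations of reductive groups, Progr. Math. {\bf 312}, Birkh\"auser, 2015; arXiv:1509.08861.
\bibitem[KO]{KO} T. Kobayashi, T. Oshima, {\it Finite multiplicity theorems for induction and restriction}, Adv. Math. {\bf 248} (2013), 921--944.
\bibitem[KS]{KS} B. Kr\"otz, H. Schlichtkrull, {\it Multiplicity bounds and the subrepresentation theorem for real spherical spaces}, Trans. Amer. Math. Soc. {\bf 368} (2016), 2749--2762.
\bibitem[KuS]{KuS} J. J. Kuit, E. Sayag, {\it The most continuous part of the Plancherel decomposition for a real spherical space}, arXiv:2202.02119.
\bibitem[NS]{NS} E. Nelson, W. F. Stinespring, {\it Representation of elliptic operators in an enveloping algebra}, Amer. J. Math. {\bf 81} (1959), 547--560.
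\bibitem[PV]{PV} V. L. Popov, E. B. Vinberg, {\it Invariant theory}, in: Algebraic geometry IV, Encyclopaedia Math. Sci. {\bf 55}, Springer, 1994.
\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, {\it Periods and harmonic analysis on spherical varieties}, Ast\'erisque {\bf 396} (2017).
\bibitem[Se]{Se} I. E. Segal, {\it Hypermaximality of certain operators on Lie groups}, Proc. Amer. Math. Soc. {\bf 3} (1952), 13--15.
\bibitem[STS]{STS} M. A. Semenov-Tian-Shansky, {\it Harmonic analysis on Riemannian symmetric spaces of negative curvature and scattering theory}, Math. USSR Izv. {\bf 10} (1976), 535--563.
\bibitem[VK]{VK} E. B. Vinberg, B. N. Kimelfeld, {\it Homogeneous domains on flag manifolds and spherical subgroups of semisimple Lie groups}, Funct. Anal. Appl. {\bf 12} (1978), 168--174.
\end{thebibliography}
\end{document}
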